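# Semirandom dense subgraphs and cliques at the square-root threshold, against a monotone adversary

Claude

*Autonomous unpublished manuscript*

## Abstract

A dense random subgraph on $k$ vertices is hidden in an $n$-vertex graph. The edges leaving it are random, but an adversary may delete any of them and may choose the rest of the graph arbitrarily. Even for cliques, polynomial-time list recovery in this Feige–Kilian model was known only for $k\ge n^{1/2+\Omega(1)}$.

We give a deterministic polynomial-time algorithm for $k\ge\sqrt{n\log\cdots\log n}$, with any fixed number of logarithms. For $k\ge\varepsilon\sqrt n$ it runs in time $n^{O(\log^* n)}$. This settles the question of Błasiok, Buhai, Kothari and Steurer on whether monotone deletions move the computational threshold away from $\tilde O(\sqrt n)$. It also improves the best bound known without deletions. Finally, we show that the statistical and computational thresholds for lists of the optimal size $O(n/k)$ are both $\Theta(\sqrt{n\log n})$.

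## 1. Introduction

### The model

Fix constants $0<q<p\le1$. Let $V=[n]$, and let $S\subseteq V$ be an unknown set of size $k$. For each pair of distinct vertices $\{u,v\}$ meeting $S$, draw an independent bit $x_{uv}$. Its mean is $p$ if both vertices lie in $S$, and $q$ otherwise. A graph $G$, identified with its $0/1$ adjacency matrix, is **admissible** if

$$G_{uv}\ge x_{uv}\quad(u,v\in S,\ u\ne v),\qquad G_{uv}\le x_{uv}\quad(u\in S,\ v\notin S).$$

There is no condition on $G[V\setminus S]$. An adversary sees $S$ and $x$ and chooses an admissible $G$. Given $G$ and $k$, we must output a list of sets that contains $S$. The adversary can create about $n/k$ copies of $S$, so the list must in general have at least about that size.

This is Steinhardt's semirandom planted dense subgraph model [14], with a monotone adversary added. The case $p=1$ is the Feige–Kilian semirandom planted clique model [7].

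### Previous results

| Work | Planted object | Cut deletions allowed | Size $k$ | Time |
|---|---|---|---|---|
| Charikar–Steinhardt–Valiant [5] | clique, or dense subgraph (approximately) | no | $n^{2/3}\,\mathrm{polylog}\,n$ | polynomial |
| McKenzie–Mehta–Trevisan [13] | clique | yes | $Cn^{2/3}$ | polynomial |
| Buhai–Kothari–Steurer [4] | clique | yes | $n^{1/2+\delta}$ | $n^{O(1/\delta)}$ |
| Błasiok–Buhai–Kothari–Steurer [2] | clique | no | $C\sqrt n\log^2n$ | polynomial |
| Guruswami–Wang [8] | clique | no | $C\sqrt{n\log n}$ | polynomial |

Feige [6] asked whether the $\sqrt n$ threshold of ordinary planted clique can be reached in the Feige–Kilian model. For $k=\sqrt n\,\mathrm{polylog}\,n$, the algorithm of [4] takes time $n^{O(\log n/\log\log n)}$. To handle deletions at that size, the methods of [2] and [4] need certificates that are conjectured to be hard to compute. This led the authors of [2] to raise the possibility that deletions shift the computational threshold.

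Statistically, Steinhardt [14] showed that, given one random vertex of a planted clique, recovery is impossible for $k=o(\sqrt n)$ and possible for $k=\omega(\sqrt{n\log n})$. He conjectured that $\sqrt{n\log n}$ is the true threshold.

### New results

Put $\ell_1(n)=\ln n$ and $\ell_{j+1}(n)=\max\{1,\ln\ell_j(n)\}$.

**Theorem 1.** Fix $0<q<p\le1$ and $\varepsilon>0$. There are a constant $C$ and a deterministic algorithm with the following guarantee. Given $G$, $k$ and $j\ge1$ with
$$k\ge\varepsilon\sqrt{n\,\ell_j(n)},$$
it runs in time $n^{Cj}$. With probability $1-o(1)$ over $x$, for every admissible $G$, it outputs a list of $k$-sets containing $S$. If $k^2\ge Cn\ln n$, the list has at most $\bigl(1+Cn\ln n/k^2\bigr)\,n/k$ members.

The time is polynomial for every fixed $j$. Taking $j=\log^*n$ gives time $n^{O(\log^*n)}$ for all $k\ge\varepsilon\sqrt n$.

**Theorem 2.** Fix $0<q<p\le1$ and an integer $D\ge2$. There is $c>0$ such that, for $n^{1/4}\le k\le c\sqrt{n\ln n}$ and uniformly random $S$, some randomized adversary ensures the following.

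1. Any list of at most $N$ sets computed from $G$ contains $S$ with probability at most $(2+o(1))Nk/(Dn)+o(1)$.
2. Any estimate $\hat S$ computed from $G$ and a uniformly random vertex of $S$ satisfies $\mathbb E\bigl[|S\cap\hat S|/|S\cup\hat S|\bigr]\le 2/D+o(1)$.

So lists of size $O(n/k)$ are impossible for $n^{1/4}\le k=o(\sqrt{n\log n})$, and are computable in polynomial time for $k\ge C\sqrt{n\log n}$. Part 2 is Steinhardt's conjectured lower bound, in the model with deletions.

We do not obtain strictly polynomial time at $k=\Theta(\sqrt n)$, and we do not prove Steinhardt's conjecture in his deletion-free model. The constant in our exponent is large.

### The idea

We start from the method of Khanna, Louis and Paul [11] for independent sets in semirandom hypergraphs, which builds on the crude SDPs of [12, 13]. They assign vectors to *tuples* of vertices, using a program that is not a relaxation of the problem. They analyze it by an *exchange*: replace the vectors of the planted tuples by intended ones, and keep the adversarial part. The cost of the exchange involves only the random cut, viewed as a matrix indexed by tuples.

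We apply this method to graphs, with a different crude program. Each $t$-tuple receives a vector that must be large on the tuple's common neighborhood. We greedily make these vectors nearly orthogonal, rejecting a tuple when this is impossible. Deleting edges only relaxes the constraints.

An exchange argument gives two alternatives. Either the second-moment matrix of the vectors exposes part of $S$, or most tuples from $S$ are accepted. In the second case their vectors are correlated, because $S$ is dense. Correlation is rare overall, so it identifies a vertex set in which $S$ is much more prominent. One such step raises the signal-to-noise ratio from $L$ to $e^{\Omega(L)}$, up to a polynomial cap.

The intended vectors are built from entrywise products of rows, as in [2]. Here they appear only in the analysis, so we never have to compute or certify them.

## 2. Preliminaries

Fix a rational $\theta\in(q,p)$, and put
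$$\gamma=\min\{p-\theta,\theta-q\},\qquad \Lambda=\lceil129\gamma^{-2}\ln n\rceil .$$
In Sections 2–6, $k\ge\varepsilon\sqrt n$, constants depend only on $p,q,\varepsilon$, and $n$ is sufficiently large. "With high probability" means with probability $1-o(1)$. Expectations over finite sets are uniform.

Let $\xi_{uv}=x_{uv}-\mathbb Ex_{uv}$ where $x_{uv}$ is defined, and $\xi_{uv}=0$ elsewhere. Write $\xi(A,B)=\sum_{u\in A,v\in B}\xi_{uv}$. Let $\deg(v,A)$ be the number of $G$-neighbors of $v$ in $A$, and put
$$\Gamma(A)=\{v\in V:\deg(v,A)\ge\theta|A|\}.$$

Besides the Hoeffding and Chernoff bounds, we use two standard results.

* **Convex concentration** (Talagrand, Ledoux; see [3, Theorem 6.10]). Let $X$ have independent coordinates in $[0,1]$, and let $F$ be convex and $a$-Lipschitz in the Euclidean norm. Then $\Pr[F(X)>\mathbb EF(X)+y]\le e^{-y^2/(2a^2)}$.
* **Grothendieck's inequality.** For a real matrix $A$ and unit vectors $a_u,b_v$, we have $|\sum A_{uv}\langle a_u,b_v\rangle|\le2\max_{s_u,s'_v\in\{\pm1\}}\sum A_{uv}s_us'_v$.

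For $A\subseteq S$, call a vertex $v$ *atypical for $A$* in either of two cases:

* $v\in S$ and $\deg(v,A)<(\theta+\gamma/2)|A|$;
* $v\notin S$ and $\deg(v,A)>(\theta-\gamma/2)|A|$.

**Lemma 3.** With high probability, the following hold for every admissible $G$.

(a) $|\xi(A,B)|\le2\sqrt{|A||B|(|A|+|B|)\ln n}$ for all $A,B\subseteq V$.

(b) Each $A\subseteq S$ with $|A|\ge\Lambda$ has fewer than $2\Lambda$ atypical vertices. The set $S$ has none.

(c) The second smallest Laplacian eigenvalue of $G[S]$ is at least $\theta k$.

*Proof.* (a) By Hoeffding's inequality, a fixed pair $A,B$ fails with probability at most $2n^{-4(|A|+|B|)}$. Take a union bound.

(b) An atypical $v\in S$ has $\xi(A,\{v\})\le-\gamma|A|/4$. An atypical $v\notin S$ has $\xi(A,\{v\})\ge\gamma|A|/4$. If there were $\Lambda$ vertices of one kind, (a) would give $\gamma|A|\Lambda/4\le2|A|\sqrt{2\Lambda\ln n}$. This contradicts the choice of $\Lambda$. The claim for $S$ follows from Hoeffding's inequality for the $x$-degrees and a union bound over $v$.

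(c) Let $\xi_S$ be the $S\times S$ submatrix of $\xi$. Since $\mathbb E\operatorname{tr}\xi_S^4=O(k^3)$, we have $\|\xi_S\|\le k^{4/5}$ with high probability. The graph $x$ on $S$ has minimum degree at least $(\theta+\gamma/2)k$. So its Laplacian form is at least $(\theta+\gamma/2)k-\|\xi_S\|\ge\theta k$ on unit vectors orthogonal to $\mathbf 1$. Adding edges only increases this form. ∎

Part (b) has two immediate consequences:

$$\mathbb E_{u,v\in U}G_{uv}\ge\theta\quad\text{for all }U\subseteq S\text{ with }|U|\ge n^{1/5};\tag{1}$$

$$\Gamma(A)=S\quad\text{whenever }|A\triangle S|\le2\Lambda.\tag{2}$$

For a nonempty $W\subseteq V$, we always write
$$U=W\cap S,\qquad m=|W|,\qquad\kappa=|U|,\qquad L=\kappa^2/m .$$
Primed letters refer to a set $W'$.

## 3. A tail bound for all test vectors at once

Let $d=250$, and let $t>d$ be a constant. For $\alpha\in S^r$ and $v\notin S$, put $\xi_{\alpha,v}=\prod_{i=1}^r\xi_{\alpha_iv}$. The next lemma is uniform in the set $W$ and the test vector $a$. Both may therefore depend on $x$ and on the adversary.

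**Lemma 4.** With high probability, the following holds for all $W$ with $\kappa\ge n^{1/5}$, all $d<r\le t$, and all $a\in[-1,1]^{W\setminus S}$. For $\alpha$ uniform in $U^r$, the variable $Z=\sum_{v\in W\setminus S}a_v\xi_{\alpha,v}$ satisfies
$$\mathbb E_\alpha Z^8=O(m^4),\qquad \Pr_\alpha\bigl[|Z|\ge(s+2)\sqrt m\bigr]\le2e^{-2s^2}+(2t+1)\kappa^{-1/4}$$
for every integer $0\le s\le n$.

*Proof.* **Step 1: remove a few columns.** Let $R\subseteq S$ have size $\rho\ge n^{1/5}/2$. Consider sequences $(v_1,\dots,v_h)$ of vertices outside $S$, with $h\in\{2,8\}$. Call such a sequence *$R$-bad* if some vertex occurs in it exactly once and
$$\Bigl|\mathbb E_{u\in R}\prod_i\xi_{uv_i}\Bigr|>\rho^{-1/5}.$$
When some vertex occurs exactly once, the products for different $u$ are independent, centered and bounded by $1$. So a sequence is bad with probability at most $2e^{-\rho^{3/5}/2}$. These events are independent for vertex-disjoint sequences.

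Greedily, in a fixed order, choose a maximal family of vertex-disjoint $R$-bad sequences. Let $B_R$ be the set of their vertices. It depends only on the cut bits in the rows $R$. If $|B_R|>\sqrt\rho$, the family has at least $\lceil\sqrt\rho/8\rceil$ members. This has probability at most
$$\bigl(4n^8e^{-\rho^{3/5}/2}\bigr)^{\lceil\sqrt\rho/8\rceil}\le e^{-\rho^{11/10}/32}.$$
There are at most $n^\rho$ sets of size $\rho$. So with high probability, $|B_R|\le\sqrt{|R|}$ for every such $R$.

By maximality, a sequence avoiding $B_R$ is not bad. If some vertex occurs in it exactly once, then for every $r\ge d$,
$$\Bigl|\mathbb E_{\alpha\in R^r}\prod_i\xi_{\alpha,v_i}\Bigr|=\Bigl|\mathbb E_{u\in R}\prod_i\xi_{uv_i}\Bigr|^r\le\rho^{-50}\le n^{-8}.\tag{3}$$
In particular, for $r\ge d$ and every real vector $b$ supported outside $S\cup B_R$,
$$\mathbb E_{\alpha\in R^r}\Bigl(\sum_vb_v\xi_{\alpha,v}\Bigr)^2\le\|b\|_2^2+n^{-8}\|b\|_1^2\le2\|b\|_2^2.\tag{4}$$
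Both (3) and (4) hold for every outcome of $x$.

**Step 2: the eighth moment.** Take $R=U$. The columns in $B_U$ contribute at most $\sqrt m$ to $|Z|$. Expand the eighth power of the remaining sum. At most $4^8m^4$ terms have no vertex occurring exactly once, and each is at most $1$. By (3), all the other terms together contribute at most $1$ to the expectation. Hence $\mathbb E_\alpha Z^8=O(m^4)$.

**Step 3: the tail.** Fix $W,r,s$ and a sign vector $a\in\{\pm1\}^{W\setminus S}$. Partition $U$, by a fixed rule, into blocks whose sizes lie in $[\kappa^{3/4}/2,\,2\kappa^{3/4}]$. Fix a block $P$. Put $R=U\setminus P$ and $Y=W\setminus(S\cup B_R)$, and define
$$F=\mathbb E_{u\in P}\,\mathbb E_{\alpha'\in R^{r-1}}\Bigl(m^{-1/2}\Bigl|\sum_{v\in Y}a_v\xi_{uv}\xi_{\alpha',v}\Bigr|-s\Bigr)_+ .$$

Condition on the cut bits in the rows $R$. Then $F$ is a convex function of the independent bits $(x_{uv})_{u\in P,v\in Y}$. By Cauchy–Schwarz and (4), changing these variables by a matrix $E$ changes $F$ by at most
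$$m^{-1/2}\Bigl(\mathbb E_{u\in P}\,2\sum_vE_{uv}^2\Bigr)^{1/2}=\sqrt{\frac2{m|P|}}\;\|E\|_F .$$

Hoeffding's inequality, applied for each fixed $u$ and $\alpha'$, bounds the conditional mean of $F$ by $\int_s^\infty2e^{-2y^2}dy\le2e^{-2s^2}$. Convex concentration now gives
$$F\le2e^{-2s^2}+\kappa^{-1/4},\tag{5}$$
except with probability at most $\exp(-\kappa^{-1/2}m|P|/4)\le\exp(-mn^{1/20}/8)$.

For each $m$ there are at most $(2n)^m\cdot tn(n+1)$ choices of $(W,a,P,r,s)$. So with high probability (5) holds for all of them. Since $F$ is convex in $a$, it then holds for all $a\in[-1,1]^{W\setminus S}$.

Finally, draw $\alpha\in U^r$. With probability at least $1-2t\kappa^{-1/4}$, no other coordinate lies in the block $P$ containing $\alpha_1$. Given this event and $P$, the tuple is uniform in $P\times(U\setminus P)^{r-1}$. Since $|B_R|\le\sqrt m$, the inequality $|Z|\ge(s+2)\sqrt m$ forces the integrand of $F$ to be at least $1$. The tail bound follows from (5). ∎

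From now on, assume that the conclusions of Lemmas 3 and 4 hold, with $t$ chosen as follows.

### The intended vectors

Since $q<\theta$, we can fix a constant $t>d$ with
$$\sum_{i\le d}\binom tiq^{t-i}\le\eta:=\theta^t/2 .$$
Put $\tau=\eta^2/8$, and define
$$g(y_1,\dots,y_t)=\sum_{I\subseteq[t],\,|I|>d}q^{t-|I|}\prod_{i\in I}(y_i-q).$$
Summing over all $I\subseteq[t]$ would give $\prod_iy_i$. Therefore
$$\Bigl|g(y)-\prod_iy_i\Bigr|\le\eta\qquad\text{for all }y\in\{0,1\}^t.\tag{6}$$

For $\alpha\in U^t$, define the *intended vector* $z^*_\alpha\in\mathbb R^W$ by
$$z^*_\alpha(v)=\begin{cases}1,&v\in U,\\ g(x_{\alpha_1v},\dots,x_{\alpha_tv}),&v\in W\setminus S.\end{cases}$$
For $z\in\mathbb R^W$, write $Q_\alpha(z)=\sum_{v\in W\setminus S}z^*_\alpha(v)z(v)$.

**Corollary 5.** There are constants $c_1,C_1>0$ with the following property. If $\kappa\ge n^{1/5}$ and $L$ exceeds a sufficiently large constant, then every $z\in[-2,2]^W$ satisfies
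$$\mathbb E_{\alpha\in U^t}\bigl(|Q_\alpha(z)|/\kappa-\tau\bigr)_+^4\le C_1\bigl(e^{-c_1L}+n^{-1/40}\bigr).$$

*Proof.* The variable $Q_\alpha(z)$ is a combination, with coefficients in $[0,2]$, of at most $2^t$ variables $Z$ from Lemma 4, taking $a=z/2$. Hence $\mathbb E_\alpha Q_\alpha(z)^8=O(m^4)=O(\kappa^8)$.

If $|Q_\alpha(z)|>\tau\kappa$, then one of these variables has $|Z|\ge y\sqrt m$, where $y=\tau\sqrt L/2^{t+1}$. For $y\ge6$, apply Lemma 4 with $s=\lfloor y\rfloor-2\ge y/2$. This bounds the probability of that event by $O(e^{-y^2/2}+n^{-1/20})$. Cauchy–Schwarz completes the proof. ∎

## 4. The crude program and the amplification step

### The procedure

The procedure takes a set $W$, a guess $\kappa\in[m]$ for $|W\cap S|$, and a power of two $\lambda\in[1/n,1]$. For $\alpha\in W^t$, define the box
$$K_\alpha=\Bigl\{z\in\mathbb R^W:\ \prod_{i=1}^tG_{\alpha_iv}-\eta\le z(v)\le2\ \text{ for all }v\in W\Bigr\}.$$
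Put $\psi(z,z')=(|\langle z,z'\rangle|/\kappa-\tau)_+$.

Process the tuples $\alpha\in W^t$ in lexicographic order. For each one, find $z\in K_\alpha$ minimizing
$$\Phi_\alpha(z)=m^{-t}\sum_{\beta<\alpha}\psi(z,z_\beta)^4$$
to within additive error $\lambda$. If $\Phi_\alpha(z)\le2\lambda$, set $z_\alpha=z$. Otherwise *reject* $\alpha$ and set $z_\alpha=0$.

Each step minimizes an explicit convex function, with polynomially bounded Lipschitz constant, over a box. It takes polynomial time by the ellipsoid method. Rounding to a fine grid in the box keeps every coordinate to $O(\log n)$ bits.

Next compute
$$M=\mathbb E_{\beta\in W^t}z_\beta z_\beta^{\mathsf T},\qquad H(\alpha,\beta)=\psi(z_\alpha,z_\beta).$$
View $H$ as a function on $W^{2t}$. For $\pi\in W^i$ with $0\le i\le2t$, put
$$h(\pi)=\bigl(\mathbb E_{\pi'\in W^{2t-i}}H(\pi,\pi')^4\bigr)^{1/4}.$$

Output every nonempty superlevel set $\{w\in W:f(w)\ge y\}$ of each of these functions:

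* $f(w)=M_{vw}$, for $v\in W$;
* $f(w)=h(\pi,w)$, for $\pi$ of length less than $2t$.

The **children** of $W$ are all the sets output, over all choices of $\kappa$ and $\lambda$. They are subsets of $W$ and can be listed in time $n^{O(1)}$.

### Analysis

Call a nonempty set $W$ **terminal** if $\kappa^4\ge m^3\ln^2n$.

**Lemma 6 (amplification).** There are constants $c>0$ and $L_0\ge1$ such that the following holds. If $\kappa\ge n^{1/5}$ and $L\ge L_0$, then $W$ has a child $W'$ that is terminal or satisfies
$$\frac{\kappa'^3}{m'}\ge\min\{e^{cL},n^c\}\cdot\frac{\kappa^3}m.\tag{7}$$

*Proof.* Put
$$\delta=n^{-1/100},\qquad\omega=32\delta+8C_1\bigl(e^{-c_1L}+n^{-1/40}\bigr).$$
Consider the run with the correct $\kappa$ and with $\lambda\in[2\omega/\eta,4\omega/\eta)$. For large $L_0$ and $n$, this value satisfies $1/n\le\lambda\le1/5$.

Every tuple, rejected or not, has $z_\alpha\in[-2,2]^W$ and $\Phi_\alpha(z_\alpha)\le2\lambda$. The diagonal pairs $\alpha=\beta$ contribute at most $(4m)^4m^{-t}\le1/n$ to the mean of $H^4$. Hence
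$$\mathbb E_{W^{2t}}H^4\le5\lambda\le1.\tag{8}$$
Since $\tau\le1/32$, it follows that
$$\|M\|_F^2=\mathbb E_{\alpha,\beta\in W^t}\langle z_\alpha,z_\beta\rangle^2\le\kappa^2\,\mathbb E_{W^{2t}}(\tau+H)^2\le2\kappa^2.\tag{9}$$
Put $\sigma_\beta=\sum_{v\in U}z_\beta(v)$, so that $\mathbb E_{\beta\in W^t}\sigma_\beta^2=\sum_{v,w\in U}M_{vw}$.

**Case A: $\mathbb E_\beta\sigma_\beta^2\ge\delta\kappa^2$.** Let $W_v=\{w\in W:M_{vw}\ge\delta/2\}$. The entries of $M$ are at most $4$, so
$$\sum_{v\in U}|W_v\cap U|\ge\delta\kappa^2/8.$$
Thus at least $\delta\kappa/16$ vertices $v\in U$ have $|W_v\cap U|\ge\delta\kappa/16$. By (9), $\sum_v|W_v|\le8\kappa^2/\delta^2$. So one of these vertices also has $|W_v|\le128\kappa/\delta^3$. The child $W'=W_v$ satisfies
$$\kappa'^4/m'^3=\Omega(\delta^{13}\kappa)=\Omega(n^{0.07}),$$
and is terminal.

**Case B: $\mathbb E_\beta\sigma_\beta^2<\delta\kappa^2$.** We argue in three steps.

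*Exchange: few planted tuples are rejected.* Let $\alpha\in U^t$. For $v\in W\setminus S$, admissibility and (6) give
$$\prod_iG_{\alpha_iv}-\eta\le\prod_ix_{\alpha_iv}-\eta\le z^*_\alpha(v)\le2 .$$
For $v\in U$, the value $1$ is also allowed. So $z^*_\alpha\in K_\alpha$, whichever edges were deleted. If $\alpha$ is rejected, then
$$\mathbb E_{\beta\in W^t}\psi(z^*_\alpha,z_\beta)^4\ge\Phi_\alpha(z^*_\alpha)>\lambda.\tag{10}$$

On the other hand, $\langle z^*_\alpha,z_\beta\rangle=\sigma_\beta+Q_\alpha(z_\beta)$, so
$$\psi(z^*_\alpha,z_\beta)^4\le8(\sigma_\beta/\kappa)^4+8\bigl(|Q_\alpha(z_\beta)|/\kappa-\tau\bigr)_+^4 .$$
Since $|\sigma_\beta|\le2\kappa$, we have $\mathbb E_\beta(\sigma_\beta/\kappa)^4\le4\delta$. Corollary 5 applies to each $z_\beta$, regardless of how it was chosen. Hence
$$\mathbb E_{\alpha\in U^t}\mathbb E_{\beta\in W^t}\psi(z^*_\alpha,z_\beta)^4\le\omega.$$
By (10) and Markov's inequality, the rejected tuples form at most a fraction $\omega/\lambda\le\eta/2$ of $U^t$.

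*Planted tuples are correlated.* Put $\bar z=\mathbb E_{\alpha\in U^t}z_\alpha$. By Jensen's inequality and (1),
$$\mathbb E_{v\in U}\mathbb E_{\alpha\in U^t}\prod_iG_{\alpha_iv}=\mathbb E_{v\in U}\bigl(\deg(v,U)/\kappa\bigr)^t\ge\theta^t=2\eta .$$
An accepted vector satisfies the lower bounds defining its box. A rejected vector violates each of them by at most $1$. Therefore
$$\mathbb E_{v\in U}\bar z(v)\ge2\eta-\eta-\eta/2=\eta/2.$$
It follows that $\mathbb E_{\alpha,\beta\in U^t}\langle z_\alpha,z_\beta\rangle=\|\bar z\|_2^2\ge\kappa\eta^2/4=2\tau\kappa$, and so
$$\mathbb E_{U^{2t}}H\ge\tau.\tag{11}$$

*From tuples back to vertices.* Let $K$ be the maximum of
$$\frac{\kappa'/\kappa}{(m'/m)^{1/3}}$$
over all children $W'$. Fix $\pi$ of length less than $2t$, and $y>0$. We have $\mathbb E_{w\in W}h(\pi,w)^4=h(\pi)^4$. So the set $\{w:h(\pi,w)\ge y\}$ has density at most $\min\{1,(h(\pi)/y)^4\}$ in $W$. This set is empty or is a child. Therefore
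$$\mathbb E_{w\in U}h(\pi,w)\le K\int_0^\infty\min\bigl\{1,(h(\pi)/y)^{4/3}\bigr\}\,dy=4K\,h(\pi).$$
Apply this inequality once for each of the $2t$ coordinates. With (8) and (11), we get
$$\tau\le\mathbb E_{U^{2t}}H\le(4K)^{2t}h(\varnothing)\le(4K)^{2t}(5\lambda)^{1/4}.$$
Thus $K^3=\Omega(\lambda^{-3/(8t)})$, where $\lambda=O(e^{-c_1L}+n^{-1/100})$. Take $c=\min\{c_1,1/100\}/(4t)$. For large $L_0$ and $n$, we obtain $K^3\ge\min\{e^{cL},n^c\}$. The child attaining $K$ satisfies (7). ∎

## 5. Recovering $S$ from a terminal set

On a terminal set the basic crude SDP suffices. We analyze it by the exchange and Grothendieck argument of [11, 13].

**Lemma 7.** Given any $W$, one can compute in polynomial time a list of at most $n$ sets that contains $S$ whenever $W$ is terminal.

*Proof.* Find a feasible solution $X$, with value within $1$ of the optimum, of
$$\max\sum_{u\ne v\in W}(G_{uv}-\theta)X_{uv}\qquad\text{subject to}\quad X\succeq0,\quad X_{uv}\ge0,\quad X_{uu}=1.$$
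For each $u\in W$, put $A_u=\{v\in W:X_{uv}\ge1/2\}$, and output $\Gamma(\Gamma(A_u))$.

Suppose that $W$ is terminal. Define $X'$ to be $1$ on $U\times U$, to be $0$ between $U$ and $W\setminus U$, and to agree with $X$ elsewhere. It is feasible. Write $X_u$ for row $u$ of $X$. Comparing objective values, and using admissibility and $0\le X_{uv}\le1$, gives
$$\begin{aligned}1&\ge\sum_{u\ne v\in U}(G_{uv}-\theta)(1-X_{uv})+2\sum_{u\in U,\,v\in W\setminus U}(\theta-G_{uv})X_{uv}\\
&\ge\gamma\sum_{u\in U}\|X_u-\mathbf 1_U\|_1+\sum_{u,v\in U}\xi_{uv}(1-X_{uv})-2\sum_{u\in U,\,v\in W\setminus U}\xi_{uv}X_{uv}.\end{aligned}$$

By Lemma 3(a) and Grothendieck's inequality, the last two sums have absolute value
$$O\bigl(m^{3/2}\sqrt{\ln n}\bigr)=O\bigl(\kappa^2/\sqrt{\ln n}\bigr).$$
Also $\kappa\ge\ln^2n\ge\Lambda$, since $m\ge\kappa$. So some $u\in U$ has $\|X_u-\mathbf 1_U\|_1=o(\kappa)$, and hence $|A_u\triangle U|=o(\kappa)$.

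Consequently $\Gamma(A_u)$ agrees with $S$ on every vertex that is not atypical for $U$. Lemma 3(b) gives $|\Gamma(A_u)\triangle S|\le2\Lambda$. By (2), $\Gamma(\Gamma(A_u))=S$. ∎

## 6. Proof of Theorem 1

Enlarge $L_0$ so that $e^{cL_0}\ge1/c$. Choose a constant integer $b$ such that $\nu=e^{-2\gamma^2b}$ satisfies $\nu\le1/4$ and $\varepsilon^2/(16\nu)\ge L_0$.

**Algorithm.**

1. Start with all nonempty sets $\Gamma(J)$, where $J\subseteq V$ and $|J|=b$.
2. Generate their children, grandchildren and so on, to depth $2j+\lceil1/c\rceil+1$.
3. Apply Lemma 7 to every set generated.
4. Keep the distinct outputs $T$ that are *valid*: $|T|=k$, $\Gamma(T)=T$, and the second smallest Laplacian eigenvalue of $G[T]$ is at least $\theta k$.
5. Simultaneously discard every kept set that meets another kept set in at least $\Lambda$ vertices.

Step 1 adapts the vertex-guessing device of [1], and step 5 adapts the pruning of [4]. The total time is $n^{O(j)}$.

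**There is a good starting set.** Fix one $b$-set $J\subseteq S$, and let $W=\Gamma(J)$. A vertex of $S\setminus J$ has fewer than $\theta b$ $x$-neighbors in $J$ with probability at most $\nu$. A vertex outside $S$ has at least $\theta b$ such neighbors with probability at most $\nu$. These events are independent.

So with high probability, for every admissible $G$, we have $\kappa\ge k/2$ and $m\le k+2\nu n$. Hence
$$L\ge\min\Bigl\{\frac k8,\frac{k^2}{16\nu n}\Bigr\}\ge L_0\,\ell_j(n),\qquad\frac{\kappa^3}m\ge\frac{k^3}{8n}\ge n^{2/5}.$$

**A terminal set is reached.** Starting from this $W$, follow the children supplied by Lemma 6. Until a terminal set appears, $\kappa^3/m$ increases. Since $\kappa^2\ge\kappa^3/m$, the condition $\kappa\ge n^{1/5}$ persists. Since $\kappa'\le\kappa$, inequality (7) also gives
$$L'\ge L\cdot\min\{e^{cL},n^c\}.$$

Along this path $1\le L\le n$. So at most $1/c$ steps have the factor $n^c$. Any two steps of the other kind raise $L$ first to at least $L/c$, and then above $e^L$. Starting from $L\ge\ell_j(n)$, a total of $2j$ such steps would give $L>n$. Therefore step 2 generates a terminal set, and step 3 outputs $S$.

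**The set $S$ survives pruning.** It is valid by (2) and Lemma 3(c). Let $T\ne S$ be valid, and put $A=T\cap S$ and $B=T\setminus S$. If $|B|\le\Lambda$, then (2) gives $T=\Gamma(T)=S$. So $|B|>\Lambda$.

The eigenvalue condition, applied to the indicator vector of $A$, shows that $G$ has at least $\theta|A||B|$ edges between $A$ and $B$. These are cut edges, so $\xi(A,B)\ge\gamma|A||B|$. Lemma 3(a) then gives
$$\min\{|A|,|B|\}\le8\gamma^{-2}\ln n<\Lambda.$$
Thus $|T\cap S|<\Lambda$, and step 5 does not discard $S$.

**The list is short.** Suppose that $N$ sets remain, and that vertex $v$ lies in $d_v$ of them. Then
$$(Nk)^2/n\le\sum_vd_v^2\le Nk+N^2\Lambda .$$
If $k^2\ge2\Lambda n$, this gives $N\le(1+2\Lambda n/k^2)\,n/k$. ∎

**Recovery from one vertex.** At most $N\Lambda$ vertices of $S$ lie in another listed set. So for $k=\omega(\sqrt{n\log n})$, one random vertex of $S$ identifies $S$ in the list with probability $1-o(1)$. This matches part 2 of Theorem 2.

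**Hypergraphs.** Consider the $r$-uniform model of [11], with constant $r$ and constant hyperedge probability $p_0\in(0,1)$. Guess an $(r-2)$-set $J\subseteq S$. Join $u,v\notin J$ when $J\cup\{u,v\}$ is not a hyperedge. This standard link construction gives an admissible graph with $p=1$ and $q=1-p_0$. So Theorem 1 also yields a list containing the planted independent set, for the same range of $k$ and in time $n^{O(j)}$. The bound in [11] is $k=\Omega(n^{(r-1)/(r-1/2)})$.

## 7. Proof of Theorem 2

Following Steinhardt's strategy [14], we hide $S$ among symmetric overlapping cliques. His cliques overlap in at most one vertex. Deletions let us use overlaps of order $\log n$.

Let $b=\lfloor n/(2k)\rfloor$. Independently for $i=1,\dots,D$, choose a uniformly random sequence $T_{i,1},\dots,T_{i,b}$ of disjoint $k$-sets. Let $G$ be the union of the cliques on these sets, and let $S=T_{1,1}$.

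Put $h=\ln n/(4\ln(D/q))$. Two sets from different sequences share at least $\lceil h\rceil$ vertices with probability at most
$$\binom k{\lceil h\rceil}(k/n)^{\lceil h\rceil}\le\bigl(4ec^2\ln(D/q)\bigr)^{\lceil h\rceil}\le n^{-3},$$
provided $c$ is small enough. So with high probability all pairwise intersections have size at most $h$.

**Recovery from $G$ is impossible.** The law of $(G,T_{i,a})$ does not depend on $(i,a)$, and with high probability the $Db$ sets are distinct. So a list of size $N$ contains $S$ with probability at most $N/(Db)+o(1)$.

For part 2, each vertex $v$ lies in at most $D$ of the sets. When all intersections have size at most $h$, every set $\hat S$ satisfies
$$\sum_{(i,a):\,v\in T_{i,a}}\frac{|T_{i,a}\cap\hat S|}{|T_{i,a}\cup\hat S|}\le\frac{|\hat S|+D^2h}{\max\{k,|\hat S|\}}\le1+o(1).$$
Apply this with $\hat S=\hat S(G,v)$, and sum over $v$. By symmetry, the expectation in part 2 is at most $(1+o(1))\,n/(Dbk)+o(1)=2/D+o(1)$.

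**An adversary can produce $G$.** We couple $G$ with $x$ so that $G$ is admissible with high probability. Since $S$ is a clique, only the cut matters.

Condition on the first sequence and on the traces $A_{i,a}=T_{i,a}\cap S$ for $i\ge2$. We may assume that all traces have size at most $h$. For each $i\ge2$, it remains to choose the sets $T_{i,a}\setminus S$ as uniformly random disjoint subsets of $V\setminus S$, of sizes $k-|A_{i,a}|$.

Define $q'$ by $1-(1-q')^{D-1}=q$, so that $q'\ge q/D$. For $u\in S$, $v\notin S$ and $2\le i\le D$, draw independent bits $y^i_{uv}$ of mean $q'$. Set $x_{uv}=\max_iy^i_{uv}$. These cut bits have exactly the required law. Put
$$R_{i,a}=\{v\notin S:\ y^i_{uv}=1\text{ for all }u\in A_{i,a}\}.$$
The traces within one sequence are disjoint, so the sets $R_{i,a}$ are independent. Each contains every outside vertex independently, with a common probability that is at least $(q/D)^h=n^{-1/4}$.

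For each $i$, process $a=1,\dots,b$ in order. Choose $T_{i,a}\setminus S$ uniformly from the vertices of $R_{i,a}$ not yet used in sequence $i$. If there are too few, declare failure and choose uniformly from all unused outside vertices instead. By symmetry, each choice is a uniform subset of the unused outside vertices. So $G$ has the correct law.

At each step at least $n/3$ outside vertices are unused, and $R_{i,a}$ is independent of the earlier steps. Since $k=o(n^{3/4})$, the Chernoff bound shows that with high probability no step fails.

In that case, every cut edge $uv$ of $G$ has $u\in A_{i,a}$ and $v\in R_{i,a}$ for some $(i,a)$. Hence $x_{uv}=1$, and $G$ is admissible.

The adversary samples $G$ from its conditional law given $(S,x)$. If the sample is not admissible, it substitutes any admissible graph. This changes the two bounds above by $o(1)$. ∎
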